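\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theorem-definition}[theorem]{Theorem-Definition}
\numberwithin{equation}{section}

\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbf E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Card}{Card}

\begin{document}

\title[Stability for regular polynomial automorphisms]{Stability and bifurcations in holomorphic families of regular polynomial automorphisms of $\C^k$}
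\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theory of stability and bifurcations to regular polynomial automorphisms (H\'enon--Sibony maps) of $\C^k$, in every dimension. For an arbitrary holomorphic family, we show that three properties are equivalent: the saddle cycles attached to the Julia set move holomorphically, the sum of the positive Lyapunov exponents of the equilibrium measure is pluriharmonic, and almost all points of the Julia set move holomorphically without collisions. In a stable family, every ergodic measure of large entropy on the Julia set can be followed over the whole parameter space, through measurable conjugacies. No assumption of dissipativity or non-resonance is needed.

The main new ingredient is an estimate showing that certain discriminants approximate the Lyapunov function up to a bounded error. It also implies that this function is continuous.
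\end{abstract}

\maketitle

\subsection*{Notation}
The operator $dd^c$ is normalized by $dd^c\log|t|=\delta_0$ on $\C$. We write $\omega$ for the Euclidean K\"ahler form of $\C^k$ and $\omega_{FS}$ for the Fubini--Study form of $\P^k$. If $A$ is a linear map and $E$ is a subspace with orthonormal basis $(e_i)$, we set $\jac(A|E):=\|\bigwedge_i Ae_i\|$. A point is $n$-periodic if it is fixed by $f^n$. The positive constants $C,c$ may change from line to line.

\section{Introduction}

For a holomorphic family of rational maps, the repelling cycles persist if and only if the Julia set moves holomorphically. This is the theorem of Ma\~n\'e--Sad--Sullivan \cite{MSS83} and Lyubich \cite{Ly83}. DeMarco \cite{dM03} added a third equivalent condition, the pluriharmonicity of the Lyapunov exponent. It identifies the bifurcation locus with the support of a positive closed current.

For non-invertible maps, this picture is now known in all dimensions. Berteloot, Bianchi and Dupont \cite{BBD18} established it for endomorphisms of $\P^k$, see also \cite{B19,BBr22,BBu25}. Recently Bianchi, Ji and Xie \cite{BJX26} obtained the motion of all the repelling cycles of the Julia set in arbitrary stable families. Bianchi and Rakhimov \cite{BR22} showed that stability allows one to follow every measure of large entropy. Their idea is to lift a measure to the compact space of holomorphic graphs, and to keep its Lyapunov exponents away from zero on the whole parameter space by combining plurisubharmonicity with a lower bound in terms of the entropy.

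For invertible maps, the existing theory is two-dimensional, see the survey \cite{Du22}. Dujardin and Lyubich \cite{DL15} proved that the saddles of a family of H\'enon maps persist exactly when the Julia set has a branched holomorphic motion. They assume that the family is dissipative or satisfies a non-resonance condition, see also \cite[Section 2]{CD26}. Berger and Dujardin \cite{BD17} then showed that the motion is unbranched almost everywhere for every hyperbolic measure. These works use that stable and unstable manifolds are at once Riemann surfaces and hypersurfaces, so that the $\lambda$-lemma and the Hurwitz theorem apply.

In this paper we solve the problem of extending the theory to the regular polynomial automorphisms of $\C^k$ introduced by Sibony \cite{Si99}. The proofs work for all $k\ge2$, but our subject is the case $k\geq3$, where to our knowledge no theory of stability was available. We use the scheme of \cite{BR22} to propagate hyperbolicity along graphs. The first difficulty is to produce any graph at all. There is no critical set, and the Jacobian is constant, so the relevant Lyapunov function is not the integral of a fixed function on $\C^k$.

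\subsection{Definitions and results}
Let $f$ be a regular automorphism of $\C^k$, and let $d_\pm$ be the degree of $f^{\pm1}$. There are positive integers $p,q$ with $p+q=k$ and $D:=d_+^p=d_-^q$. The equilibrium measure $\mu$ has entropy $\log D$, and it has $p$ positive and $q$ negative Lyapunov exponents. We call $J:=\Supp\mu$ the \emph{Julia set}, and we denote by $L$ the sum of the positive exponents of $\mu$. See Section \ref{s:regular} for details.

\begin{definition}\label{d:saddle}
A \emph{saddle} is a periodic point $z$ with $p$ multipliers of modulus $>1$ and $q$ multipliers of modulus $<1$. It is a \emph{$J$-saddle} if $J\cap W^u(z)$ is not contained in a proper analytic subset of the complex manifold $W^u(z)$, and the same holds for $W^s(z)$.
\end{definition}

The $J$-saddles belong to $J$, and asymptotically all periodic points are $J$-saddles (Proposition \ref{p:saddles}). For $k=2$, every saddle is a $J$-saddle \cite{BLS93a}.

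Consider a holomorphic family $(f_\lam)_{\lam\in M}$ of regular automorphisms with fixed degrees $d_\pm$. Let $\cJ$ be the set of holomorphic maps $\gamma\colon M\to\C^k$ with $\gamma(\lam)\in J_\lam$ for all $\lam$. We often refer to these maps as graphs. Set $\cF\gamma(\lam):=f_\lam(\gamma(\lam))$ and $e_\lam(\gamma):=\gamma(\lam)$.

\begin{definition}
The $J$-saddles \emph{move holomorphically} if, for every $\lam_0\in M$, every $J$-saddle of $f_{\lam_0}$ is the value at $\lam_0$ of an $\cF$-periodic $\gamma\in\cJ$ such that $\gamma(\lam)$ is a saddle for all $\lam\in M$.

An \emph{equilibrium lamination} is an $\cF$-invariant set $\mathcal L\subset\cJ$ of pairwise disjoint graphs such that $\mu_\lam(e_\lam(\mathcal L))=1$ for all $\lam\in M$.
\end{definition}

\begin{theorem-definition}\label{t:intro}
Let $(f_\lam)_{\lam\in M}$ be a holomorphic family of regular automorphisms of $\C^k$, where $M$ is a connected and simply connected complex manifold. The following properties are equivalent:
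\begin{enumerate}
\item the $J$-saddles move holomorphically;
\item $dd^cL\equiv0$ on $M$;
\item the family has an equilibrium lamination.
\end{enumerate}
When they hold, the family is called \emph{stable}.
\end{theorem-definition}

Two more equivalent conditions are given in Theorem \ref{t:equiv}. We also show that $L$ is continuous and plurisubharmonic (psh), see Corollary \ref{c:continuity}. Thus the bifurcation locus is the support of a positive closed current with continuous potential.

Our second result concerns the other invariant measures. Set
\[
h_*:=\log D-\log\min(d_+,d_-).
\]

\begin{theorem}\label{t:measures}
Let $(f_\lam)_{\lam\in M}$ be a stable family. Let $\nu$ be an ergodic $f_{\lam_0}$-invariant probability measure on $J_{\lam_0}$, of entropy larger than $h_*$. There is a unique $\cF$-invariant probability measure $\cM$ on $\cJ$ with $(e_{\lam_0})_*\cM=\nu$. For every $\lam\in M$, the measure $\nu_\lam:=(e_\lam)_*\cM$ has $p$ positive and $q$ negative exponents, and
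\[
e_\lam\colon(\cJ,\cF,\cM)\to(J_\lam,f_\lam,\nu_\lam)
\]
is a measurable isomorphism.
\end{theorem}

For $k=2$ we have $h_*=0$, in agreement with \cite{BD17}. In Theorem \ref{t:measures} the exceptional set of graphs may depend on $\lam$. We obtain pairwise disjoint graphs only for the equilibrium measure, and we do not claim a topological conjugacy on the Julia set.

\subsection{Organization of the paper}
Section \ref{s:regular} collects the facts that we need about a single map. Section \ref{s:families} deals with spaces of graphs and contains the full list of stability conditions. The main estimate is proved in Section \ref{s:estimate}, and the theorems in Section \ref{s:proofs}. In Appendix \ref{a:saddles} we count the $J$-saddles.

\section{Regular automorphisms}\label{s:regular}

\subsection{Preliminary notions}
The following facts can be found in \cite{Si99,DS05,dT10}. Let $f$ be a polynomial automorphism of $\C^k$ of degree at least $2$. Let $I^\pm$ be the indeterminacy set of $f^{\pm1}$, which lies in the hyperplane at infinity $L_\infty\subset\P^k$. The map $f$ is \emph{regular} if $I^+\cap I^-=\emptyset$. In this case $\dim I^-=p-1$ and $\dim I^+=q-1$, with $p,q$ as above, and $f^{\pm1}$ maps $L_\infty\setminus I^\pm$ into $I^\mp$.

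The Green functions $G^\pm:=\lim d_\pm^{-n}\log^+\|f^{\pm n}\|$ are continuous and psh, and the error at step $n$ is $O(d_\pm^{-n})$ on compact sets. They satisfy $G^\pm\circ f^{\pm1}=d_\pm G^\pm$. The equilibrium measure
\[
\mu:=(dd^cG^+)^p\wedge(dd^cG^-)^q
\]
has compact support, is mixing, and has entropy $\log D$. The dynamical degrees of orders $p-1$ and $p+1$ are $D/d_+$ and $D/d_-$. The inequalities of de Th\'elin therefore read as follows.

\begin{theorem}[\cite{dT08}]\label{t:dT}
A compactly supported ergodic measure of entropy $h>h_*$ has $p$ exponents at least $\frac12(h-\log(D/d_+))>0$ and $q$ exponents at most $-\frac12(h-\log(D/d_-))<0$.
\end{theorem}

We denote by $E^u\oplus E^s$ the Oseledets splitting of $\mu$. Let $\hat\mu$ be the image of $\mu$ by the map $z\mapsto(z,E^u(z))$ to $\C^k\times\mathrm{Gr}(p,k)$. Then
\begin{equation}\label{e:L}
L=\int\log\jac(D_zf|E)\,d\hat\mu(z,E).
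\end{equation}

\subsection{Distribution of the saddles}

\begin{theorem}[Dinh--Sibony \cite{DS16}]\label{t:DS}
The measures $D^{-n}\sum_{f^n(z)=z}\delta_z$ converge to $\mu$. In particular, the number of $n$-periodic points is $(1+o(1))D^n$.
\end{theorem}

For an $n$-periodic saddle $z$, set $L(z):=n^{-1}\log\jac(D_zf^n|E^u(z))$. The following complement is proved in Appendix \ref{a:saddles}, by the method of Bedford, Lyubich and Smillie \cite{BLS93a,BLS93b}.

\begin{proposition}\label{p:saddles}
Let $P_n$ be the set of $n$-periodic $J$-saddles. Then
\[
D^{-n}\Card P_n\to1\qquad\text{and}\qquad D^{-n}\sum_{z\in P_n}L(z)\to L .
\]
\end{proposition}

\section{Holomorphic families}\label{s:families}

\subsection{General definitions}\label{ss:general}
A \emph{holomorphic family} is a holomorphic map $(\lam,z)\mapsto f_\lam(z)$ on $M\times\C^k$, with $M$ connected, such that each $f_\lam$ is a regular automorphism and $d_\pm$ do not depend on $\lam$.

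Fix $\lam_0\in M$. The top-degree part of $f_\lam^{\pm1}$ vanishes only on $I^\pm_\lam$ and depends continuously on $\lam$. Hence the usual filtration is locally uniform. More precisely, there are arbitrarily small neighbourhoods $W^\pm$ of $I^\pm_{\lam_0}$ in $\P^k$, and $R>0$, such that for $\lam$ near $\lam_0$:
\begin{itemize}
\item[(F1)] $f_\lam^{\pm1}(W^\mp)\subset W^\mp$, and $f_\lam^{\pm n}\to\infty$ on $W^\mp$;
\item[(F2)] if $z\notin W^\pm$ and $\|z\|\ge R$, then $f_\lam^{\pm1}(z)\in W^\mp$ and $\|f_\lam^{\pm1}(z)\|\asymp\|z\|^{d_\pm}$.
\end{itemize}
It follows that $G^\pm_\lam$ and $\mu_\lam$ depend continuously on $\lam$, and that the bounded two-sided orbits are bounded locally uniformly in $\lam$. By Montel's theorem, $\cJ$ is a compact metrizable space for the topology of local uniform convergence, and $\cF$ is a homeomorphism of $\cJ$.

\begin{lemma}\label{l:fibres}
Let $\lam\in M$ and $z\in J_\lam$.
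\begin{enumerate}
\item If the fibre $e_\lam^{-1}(z)\subset\cJ$ has two distinct elements, there is a vector $v\neq0$ such that $(D_zf_\lam^nv)_{n\in\mathbb Z}$ is bounded.
\item The iterates of $\cF$ are equicontinuous on $e_\lam^{-1}(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\gamma\ne\gamma'$ in the fibre, and restrict them to a disc through $\lam$ on which they differ. Let $v$ be the first non-zero Taylor coefficient of $\gamma-\gamma'$ at $\lam$. The coefficient of the same order of $\cF^n\gamma-\cF^n\gamma'$ is $D_zf^n_\lam v$. It is bounded by the Cauchy estimates.

(2) Fix $r\ge1$. On the fibre, the $r$-jet of $\cF^n\gamma$ at $\lam$ is a polynomial of degree at most $r$ in the $r$-jet of $\gamma$, and it is bounded independently of $n$. As $n$ varies, we get a bounded subset of a finite-dimensional space of continuous functions on the fibre. Such a set is equicontinuous. The assertion follows, because the jets at $\lam$ separate the points of the compact space $\cJ$.
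\end{proof}

\subsection{Stability notions}
Following \cite{BBD18}, we call \emph{equilibrium web} an $\cF$-invariant probability measure $\cM$ on $\cJ$ with $(e_\lam)_*\cM=\mu_\lam$ for all $\lam$. We will obtain webs from the following remark.

\begin{lemma}\label{l:web}
Let $\cM$ be a non-zero $\cF$-invariant positive measure on a compact set of holomorphic maps $M\to\C^k$. Assume that $(e_\lam)_*\cM\le\mu_\lam$ for all $\lam$. Then a multiple of $\cM$ is an equilibrium web, and $e_\lam(\cJ)=J_\lam$ for all $\lam$.
\end{lemma}

\begin{proof}
The measure $(e_\lam)_*\cM$ is invariant and $\mu_\lam$ is ergodic, so they are proportional. By compactness, $e_\lam(\Supp\cM)=J_\lam$.
\end{proof}

Here is the complete form of Theorem \ref{t:intro}.

\begin{theorem}\label{t:equiv}
For a holomorphic family over a simply connected manifold $M$, the following are equivalent:
\begin{itemize}
\item[\bf(S1)] the $J$-saddles move holomorphically;
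\item[\bf(S2)] $dd^cL\equiv0$;
\item[\bf(S3)] $\limsup D^{-n}\Card\mathcal P_n>0$, where $\mathcal P_n$ is the set of holomorphic maps $\gamma\colon M\to\C^k$ such that $\gamma(\lam)$ is an $n$-periodic saddle for all $\lam$;
\item[\bf(S4)] $e_\lam(\cJ)=J_\lam$ for all $\lam\in M$;
\item[\bf(S5)] the family has an equilibrium lamination.
\end{itemize}
\end{theorem}

\section{A uniform estimate for the Lyapunov function}\label{s:estimate}

\subsection{Random orbit segments}
Fix $\lam_0\in M$. Choose linear coordinates $z=(x,y)\in\C^p\times\C^q$ such that the closures in $\P^k$ of
\[
H_a:=\C^p\times\{a\}\qquad\text{and}\qquad V_b:=\{b\}\times\C^q
\]
avoid $I^+_{\lam_0}$ and $I^-_{\lam_0}$, respectively. Generic coordinates will do, by the dimensions of $I^\pm$. We only consider $\|a\|,\|b\|\le1$, and we take $W^\pm$ so small that $\overline{W^+}\cap\overline{H_a}=\overline{W^-}\cap\overline{V_b}=\emptyset$. \emph{All the constants of this section are uniform in $a$, $b$, and $\lam$ near $\lam_0$.} We omit $\lam$ and write $d:=d_+$. Every statement has a symmetric version, in which $f$ is exchanged with $f^{-1}$ and $H_a$ with $V_b$.

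On both $\C^p$ and $\C^q$, let $\ell$ be a smooth psh function equal to $\log\|\cdot\|$ outside the unit ball. Then $\beta:=(dd^c\ell)^p$ on $\C^p$ and $\alpha:=(dd^c\ell)^q$ on $\C^q$ are smooth probability measures on the closed unit balls. For fixed $a$, define on $\C^p$
\[
\phi_n:=f^n(\cdot,a),\qquad\Phi_n:=x\circ\phi_n,\qquad g_n:=d^{-n}\,\ell\circ\Phi_n .
\]

\begin{lemma}\label{l:filtration}
There is a ball $\B$ containing every orbit segment $z_0,\dots,z_N$ with $z_0\in H_a$ and $z_N\in V_b$. The map $\Phi_n$ extends to an endomorphism of $\P^p$ of algebraic degree $d^n$, and $|g_N-g_n|\le Cd^{-n}$ on $\C^p$ for $N\ge n$.
\end{lemma}

\begin{proof}
By (F1), forward orbits from $H_a$ avoid $W^+$, and backward orbits from $V_b$ avoid $W^-$. By (F2), a segment as in the statement then satisfies $\|z_j\|<R$ for $j<N$. This gives the first assertion.

Let $z_n=(x_n,y_n)$ be any forward orbit from $H_a$. If $n\ge1$ and $z_n$ is large, then $z_n\in W^-$ by (F2). On $W^-\cup H_a$ we have $1+\|x\|\asymp1+\|z\|$. Hence $1+\|x_{n+1}\|\asymp(1+\|x_n\|)^d$. This gives the bound on $g_N-g_n$. It also gives $\|\Phi_n(x)\|\asymp\|x\|^{d^n}$ at infinity for fixed $n$. Since $\deg\Phi_n\le d^n$, the map $\Phi_n$ extends as claimed.
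\end{proof}

In particular, $H_a\cap f^{-N}(V_b)$ has $D^N$ points, counted with multiplicity. Choose $(a,b)$ with law $\alpha\otimes\beta$, then choose $z_0$ uniformly among these points, and set $z_j:=f^j(z_0)$. We write $\E_N$ for the expectation. Given $a$, the point $x_0$ has law
\[
D^{-N}\Phi_N^*\beta=(dd^cg_N)^p .
\]
The law of $z_j$ is
\[
\big(dd^c\,d_+^{\,j-N}\ell(x\circ f^{N-j})\big)^p\wedge\big(dd^c\,d_-^{-j}\ell(y\circ f^{-j})\big)^q .
\]
By (F1) and (F2), these potentials converge locally uniformly to $G^+$ and $G^-$. Therefore
\begin{equation}\label{e:equi}
\text{the law of $z_j$ tends to $\mu$ as $j\to\infty$ and $N-j\to\infty$.}
\end{equation}

The function
\[
\Delta_{N,a,b}(\lam):=\prod_{\Phi_N(x)=b}\det D_x\Phi_N
\]
is holomorphic in $\lam$. It vanishes when $f^N(H_a)$ is tangent to $V_b$. Set
\[
u_N:=\E_N\log|\det D_{x_0}\Phi_N|=D^{-N}\int\log|\Delta_{N,a,b}|\,d\alpha(a)\,d\beta(b).
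\]

\begin{theorem}\label{t:estimate}
For all $N\ge1$ and all $\lam$ near $\lam_0$, we have
\begin{gather}
|u_N-NL|\le C,\label{e:main}\\
0\le\int\log\|\textstyle\bigwedge^pDf^N\|\,d\mu-NL\le C.\label{e:norm}
\end{gather}
\end{theorem}

The $u_N$ are psh, and the integral in \eqref{e:norm} is continuous in $\lam$. This gives the following consequence, due to Dujardin \cite{Du07} for the continuity when $k=2$.

\begin{corollary}\label{c:continuity}
The function $L$ is continuous and psh on $M$.
\end{corollary}

The relation between exponents and tangencies goes back to Bedford--Smillie \cite{BS98} for $k=2$. See also \cite{dTDK26} for recent quantitative results in that dimension. For our purposes, it is essential that the error in \eqref{e:main} is bounded, and not just $o(N)$.

\subsection{Contraction and angles}
Let $E_j$ and $F_j$ be the tangent spaces at $z_j$ of $f^j(H_a)$ and $f^{j-N}(V_b)$. Let $s_j\in[0,1]$ be the modulus of the determinant of the union of orthonormal bases of $E_j$ and $F_j$. Fix $\kappa\ge2$ with $\|Df^{\pm1}\|\le\kappa$ on $\B$.

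\begin{lemma}\label{l:parts}
Let $P\not\equiv0$ be a vector of polynomials on $\C^p$ of degree at most $A$. For $N\ge n$, we have
\[
\Big|\int\log\|P\|\,\big((dd^cg_N)^p-(dd^cg_n)^p\big)\Big|\le CAd^{-n}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:filtration}, $dd^cg_n$ extends to a smooth semipositive form on $\P^p$ in the hyperplane class, and $g_N-g_n$ extends to a smooth function. On $\P^p$, the current $dd^c\log\|P\|$ is the difference of two positive closed currents of mass $A$, the second being $A$ times the hyperplane at infinity. By the Stokes formula, the integral equals
\[
\Big\langle dd^c\log\|P\|,\ (g_N-g_n)\sum_{i=0}^{p-1}(dd^cg_N)^i\wedge(dd^cg_n)^{p-1-i}\Big\rangle .
\]
Its modulus is at most $2pA\sup|g_N-g_n|$.
\end{proof}

The next lemma combines this with a volume estimate in the spirit of Briend--Duval \cite{BrD01}.

\begin{lemma}\label{l:contraction}
We have
\begin{align*}
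\E_N\log\big(1+\|Df^{-m}|_{E_j}\|^2\big)&\le Ce^{-cm}&&\text{for }0\le m\le j\le N,\\
\E_N\log\big(1+\|Df^{m}|_{F_j}\|^2\big)&\le Ce^{-cm}&&\text{for }0\le j\le j+m\le N.
\end{align*}
\end{lemma}

\begin{proof}
By symmetry it suffices to prove the first inequality, and we do so for fixed $a$. On $\C^p$ we can write
\[
\phi_j^*\omega^p=\|P\|^2\,d\mathrm{vol},\qquad
p\,\phi_{j-m}^*\omega\wedge\phi_j^*\omega^{p-1}=\|Q\|^2\,d\mathrm{vol}.
\]
Up to constant factors, the entries of $P$ and $Q$ are $p\times p$ Jacobian minors, so they have degree at most $pd^j$. The quotient $\Psi:=\|Q\|^2/\|P\|^2$ is the square of the Hilbert--Schmidt norm of $Df^{-m}|_{E_j}$, and
\[
\log(1+\Psi)=2\log\|(P,Q)\|-2\log\|P\| .
\]
Let $l\ge0$ and $n:=\min(N,j+l)$. Lemma \ref{l:parts} gives
\[
\int\log(1+\Psi)\,(dd^cg_N)^p\le Cd^{-l}+\int\Psi\,(dd^cg_n)^p .
\]
On the support of $(dd^cg_n)^p=D^{-n}\Phi_n^*\beta$, the maps $\phi_0,\dots,\phi_n$ take values in $\B$. Hence this measure is at most $C\kappa^{2pl}D^{-j}\phi_j^*\omega^p$. Since $\omega\le C\omega_{FS}$ on $\B$, B\'ezout's theorem gives
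\[
\int\Psi\,(dd^cg_n)^p\le C\kappa^{2pl}D^{-j}\int_{\C^p}\phi_{j-m}^*\omega_{FS}\wedge\phi_j^*\omega_{FS}^{p-1}\le C\kappa^{2pl}d^{-m}.
\]
It remains to take $l=\lfloor\eps m\rfloor$, where $\eps>0$ satisfies $\kappa^{2p\eps}<d$.
\end{proof}

\begin{lemma}\label{l:angle}
We have $\E_N\log(1/s_j)\le C$ for all $0\le j\le N$.
\end{lemma}

\begin{proof}
We start with $j=N$. Given $a$, the law of $z_N$ is the restriction of $D^{-N}x^*\beta$ to $Y:=f^N(H_a)$. It is carried by $\B$, and it is at most $CD^{-N}s_N^2$ times the volume form of $Y$. By B\'ezout's theorem, $\mathrm{vol}(Y\cap\B)\le CD^N$. Hence
\begin{equation}\label{e:end}
\E_N(s_N^{-2})\le C .
\end{equation}

For general $j$, it is enough to show that $s_j<\kappa^{-3km}$ has probability at most $Ce^{-cm}$, for every $m\ge1$. If $m>N-j$, this follows from \eqref{e:end}, since $s_N\le\kappa^{2k(N-j)}s_j$.

Assume that $m\le N-j$. By Lemma \ref{l:contraction}, outside an event of probability $Ce^{-cm}$ we have
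\[
\|Df^{-m}|_{E_{j+m}}\|\le1/2\qquad\text{and}\qquad\|Df^m|_{F_j}\|\le1 .
\]
Let $v\in E_j$ be a unit vector, and $v'$ its orthogonal projection on $F_j$. Then $\|Df^m(v-v')\|\ge2-1$, so $\|v-v'\|\ge\kappa^{-m}$. Now $s_j$ is the product of the singular values of the projection $E_j\to F_j^\perp$. Therefore $s_j\ge\kappa^{-pm}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:estimate}]
Let $\delta$ be the constant Jacobian determinant of $f$. Set
\[
U_j:=\jac(Df^j|E_0),\qquad S_m:=|\delta|^m\jac(Df^{-m}|F_N).
\]
The decomposable form $(f^{N-j})^*(dx_1\wedge\dots\wedge dx_p)$ at $z_j$ has kernel $F_j$ and norm $S_{N-j}$. Evaluating it on $E_j$, we get
\[
|\det D_{x_0}\Phi_N|=U_j\,s_j\,S_{N-j}\qquad\text{for }0\le j\le N.
\]
For fixed $a$, the function $U_j$ is the norm of a vector of polynomials in $x_0$ of degree at most $pd^j$. By Lemma \ref{l:parts}, we have $\E_N\log U_j=v_j+O(1)$, where $v_j:=\E_j\log U_j$. Symmetrically, $\E_N\log S_m=v'_m+O(1)$, where $v'_m:=\E_m\log S_m$. Lemma \ref{l:angle} then gives
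\[
u_N=v_j+v'_{N-j}+O(1)\qquad\text{for }0\le j\le N.
\]
The cases $j=N$ and $j=0$ show that $u_N-v_N$ and $u_N-v'_N$ are bounded. Hence $|u_{j+m}-u_j-u_m|\le C$. By almost additivity, $u_N/N$ has a limit $L'$ and $|u_N-NL'|\le C$.

Let us show that $L'=L$. Let $\hat\sigma_N$ be the average over $0\le j<N$ of the laws of $(z_j,E_j)$. Then
\[
v_N/N=\int\log\jac(D_zf|E)\,d\hat\sigma_N .
\]
Any limit value $\hat\sigma$ of $(\hat\sigma_N)$ projects to $\mu$, by \eqref{e:equi}. By Lemma \ref{l:contraction}, it satisfies
\[
\int\log\big(1+\|D_zf^{-m}|_E\|^2\big)\,d\hat\sigma\le Ce^{-cm}\qquad\text{for all }m .
\]
Summing over $m$, we see that $\|D_zf^{-m}|_E\|\to0$ almost everywhere. As $\mu$ is hyperbolic and $\dim E=p$, this forces $E=E^u(z)$. Thus $\hat\sigma=\hat\mu$, and \eqref{e:L} gives $L'=L$. This proves \eqref{e:main}.

By symmetry, the averaged laws of $(z_j,E_j,F_j)$ converge to the law of $(z,E^u(z),E^s(z))$ under $\mu$. So the bounds of Lemmas \ref{l:contraction} and \ref{l:angle} also hold for $\mu$, the spaces $E^u,E^s$, and the associated function $s(z)$. Outside a set of $\mu$-measure $Ce^{-cN}$, the singular values of $Df^N$ are therefore $\ge1$ on $E^u$ and $\le1$ on $E^s$. Using a basis made of the corresponding singular vectors, we obtain there
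\[
\|\textstyle\bigwedge^pD_zf^N\|\le Cs(z)^{-p}\jac(D_zf^N|E^u).
\]
The exceptional set contributes at most $CNe^{-cN}$ to the difference in \eqref{e:norm}. This proves the upper bound in \eqref{e:norm}, and the lower bound is clear.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

In Section \ref{ss:webs} we produce graphs over small discs on which $L$ is harmonic. In Section \ref{ss:persist} we show that such graphs prevent the $J$-saddles from bifurcating. In Section \ref{ss:lamination} we exclude collisions and conclude.

\subsection{From pluriharmonicity to webs}\label{ss:webs}
We count unramified sheets with the Riemann--Hurwitz formula, as in the theory of laminar currents \cite{BLS93a,dT04}.

\begin{proposition}\label{p:local}
Assume that $M$ is a disc and that $L$ is harmonic. Then every $\lam_0\in M$ is the centre of a disc $U$ such that the family restricted to $U$ satisfies {\bf(S4)}.
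\end{proposition}

\begin{proof}
By \eqref{e:main}, the subharmonic functions $u_N-NL$ are uniformly bounded on a disc $D(\lam_0,r_0)$. By Jensen's formula, the mass of $dd^cu_N$ on $U:=D(\lam_0,r)$ is at most $C/\log(r_0/r)$. Choose $r$ such that this bound is at most $1/4$. Then, on average over $(a,b)$, the function $\Delta_{N,a,b}$ has at most $D^N/4$ zeros in $U$.

By Sard's theorem, the curve
\[
Z_{a,b}:=\{(\lam,x)\in U\times\C^p:\Phi_{N,\lam}(x)=b\}
\]
is a regular level set for almost every $(a,b)$. Its projection to $U$ is proper of degree $D^N$. By Cramer's rule, $\det D_x\Phi_N$ and $d\lam$ vanish on $Z_{a,b}$ to the same order. So the total ramification of the projection is the number of zeros of $\Delta_{N,a,b}$. A component of degree $e\ge2$ has ramification at least $e-1\ge e/2$. Hence, on average, at least $D^N/2$ components have degree one.

Let $\mathcal G_{a,b}$ be the set of holomorphic maps $U\to H_a$ defined by these components, and put
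\[
\cM_N:=\frac1{ND^N}\int\sum_{\gamma\in\mathcal G_{a,b}}\sum_{j=0}^{N-1}\delta_{\cF^j\gamma}\;d\alpha(a)\,d\beta(b).
\]
These measures have mass between $1/2$ and $1$. By Lemma \ref{l:filtration}, they live on the compact set of holomorphic maps $U\to\overline\B$. Any limit value $\cM$ is $\cF$-invariant. By \eqref{e:equi}, it satisfies $(e_\lam)_*\cM\le\mu_\lam$ for all $\lam\in U$. We conclude by Lemma \ref{l:web}.
\end{proof}

\subsection{Persistence of the saddles}\label{ss:persist}
Let $z$ be a saddle of period $n$, and $\rho$ one of its unstable multipliers. A \emph{$\rho$-eigenfunction} is a holomorphic function $\varphi$ on $W^u(z)$ with $\varphi\circ f^n=\rho\varphi$. We say that $z$ is \emph{non-degenerate} if, for all such $\rho$, no non-zero $\rho$-eigenfunction vanishes on $J\cap W^u(z)$, and the same holds for $f^{-1}$. Every $J$-saddle is non-degenerate.

The next statement is the counterpart in our setting of the main result of \cite{BJX26}.

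\begin{proposition}\label{p:persist}
Assume that a family over a disc $U$ satisfies {\bf(S4)}. Let $z_0\in J_{\lam_0}$ be a non-degenerate saddle of $f_{\lam_0}$. Then there is a periodic $\gamma\in\cJ$ with $\gamma(\lam_0)=z_0$, such that $\gamma(\lam)$ is a saddle for all $\lam\in U$ and is non-degenerate outside a countable set of parameters.
\end{proposition}

\begin{proof}
Passing to an iterate, we assume that $z_0$ is fixed. Let $w(\lam)$ be its local continuation. There are $\eps>0$ and $\theta_0<1$ such that, for $\lam$ near $\lam_0$, any forward or backward orbit staying $\eps$-close to $w(\lam)$ converges to it at speed $O(\theta_0^n)$, and $w(\lam)$ is the only full orbit staying $\eps$-close. As $\cJ$ is equicontinuous, there is a disc $U_0\ni\lam_0$ such that any element of $\cJ$ which is $\eps/2$-close to $w$ at $\lam_0$ is $\eps$-close to $w$ on $U_0$.

Take $\gamma\in\cJ$ with $\gamma(\lam_0)=z_0$. Its whole orbit is $\eps$-close to $w$ on $U_0$. So $\gamma=w$ on $U_0$, and $\cF\gamma=\gamma$ on $U$. Set
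\[
\mathcal S:=\{\sigma\in\cJ:\sigma(\lam_0)\in W^u(z_0)\}.
\]
By {\bf(S4)}, we have $e_{\lam_0}(\mathcal S)=J_{\lam_0}\cap W^u(z_0)$. For $\sigma\in\mathcal S$, the maps $\cF^{-n}\sigma-\gamma$ are $O(\theta_0^n)$ on $U_0$ and locally uniformly bounded on $U$. Apply the two-constants theorem to the logarithms of their norms. For every $U'\Subset U$ we get $\theta=\theta(U')<1$ such that
\begin{equation}\label{e:theta}
\sup_{U'}\|\cF^{-n}\sigma-\gamma\|=O(\theta^n)\qquad\text{for all }\sigma\in\mathcal S .
\end{equation}

Let $\Omega$ be the component containing $\lam_0$ of the open set where $\gamma(\lam)$ is a saddle. By \eqref{e:theta}, we have $e_\lam(\mathcal S)\subset J_\lam\cap W^u(\gamma(\lam))$ for $\lam\in\Omega$.

\medskip
\noindent\textbf{Claim.} For $\lam\in\Omega$ outside a countable set, and for every unstable multiplier $\rho$ of $\gamma(\lam)$, there are non-zero $\rho$-eigenfunctions, and none of them vanishes on $e_\lam(\mathcal S)$.
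\medskip

It suffices to prove this on a connected open set $\Omega'\Subset\Omega$ containing $\lam_0$. The local unstable manifolds depend holomorphically on $\lam$. The $r$-jets at $\gamma(\lam)$ of functions on $W^u(\gamma(\lam))$ thus form a holomorphic vector bundle, on which $f_\lam^*$ acts linearly. Choose $r$ such that $|\rho|<|\rho'|^{r+1}$ for all unstable multipliers $\rho,\rho'$ over $\overline{\Omega'}$. If a germ $P$ satisfies $P\circ f_\lam=\rho P$ up to order $r$, then $\rho^nP\circ f_\lam^{-n}$ converges on $W^u(\gamma(\lam))$, locally uniformly in all the data. The limit is the unique $\rho$-eigenfunction with the same $r$-jet as $P$. So the $\rho$-eigenfunctions are identified with $\ker(f_\lam^*-\rho)$. This kernel is non-zero, as $\rho$ is already an eigenvalue on $1$-jets.

Let $\Sigma$ be the normalization of the curve of pairs $(\lam,\rho)$, where $\lam\in\Omega'$ and $\rho$ is an unstable multiplier. Outside a discrete subset of $\Sigma$, the kernels form a holomorphic subbundle of the jet bundle. Since $\Sigma$ is a smooth curve, it extends to a subbundle $\mathcal E$ over all of $\Sigma$, whose fibres are contained in the kernels. Each $\sigma\in\mathcal S$ defines a holomorphic linear form $\varphi\mapsto\varphi(\sigma(\lam))$ on $\mathcal E$. As $z_0$ is non-degenerate, these forms span the dual of $\mathcal E$ at the points above $\lam_0$. Every component of $\Sigma$ contains such a point, because $\Sigma\to\Omega'$ is proper. So the forms span the dual outside a discrete set. This proves the Claim.

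For $\lam\in\Omega\cap U'$ and $\rho$ as in the Claim, choose a $\rho$-eigenfunction $\varphi$ and $\sigma\in\mathcal S$ with $\varphi(\sigma(\lam))\ne0$. Since $\varphi(\gamma(\lam))=0$, the estimate \eqref{e:theta} gives
\[
0\neq\varphi(\sigma(\lam))=\rho^n\varphi\big(\cF^{-n}\sigma(\lam)\big)=O(|\rho|^n\theta^n).
\]
Hence $|\rho|\ge1/\theta$. By continuity, this bound holds for all unstable multipliers on $\Omega\cap U'$. The same argument for $f^{-1}$ keeps the stable multipliers away from the unit circle. Therefore $\Omega$ is closed in $U$, so $\Omega=U$. The last assertion follows from the Claim and its version for $f^{-1}$.
\end{proof}

\begin{corollary}\label{c:persist}
If $M$ is simply connected, each of {\bf(S2)} and {\bf(S4)} implies {\bf(S1)}.
\end{corollary}

\begin{proof}
In both cases, every holomorphic disc in $M$ is covered by small discs on which {\bf(S4)} holds. Under {\bf(S2)}, this is Proposition \ref{p:local}. We apply Proposition \ref{p:persist} along chains of these small discs, choosing in each overlap a parameter where the saddle is non-degenerate. By the monodromy theorem, its conclusion holds on the whole disc.

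Let $B\subset M$ be a coordinate ball, and consider a non-degenerate saddle in $J_{\lam_0}$, with $\lam_0\in B$. By the above, it continues as a saddle in $J_\lam$ along every complex line of $B$ through $\lam_0$. By the implicit function theorem, these continuations form a holomorphic map on the star-shaped domain $B$. Its values are non-degenerate on a dense subset of $B$. We can thus continue along any chain of balls, and the monodromy theorem concludes the proof.
\end{proof}

\subsection{The lamination and the end of the proofs}\label{ss:lamination}

\begin{proposition}\label{p:lamination}
Assume that $dd^cL\equiv0$, and let $\cM$ be an equilibrium web. Then $\cM$-almost every graph is disjoint from all the other graphs of $\cJ$.
\end{proposition}

\begin{proof}
Fix concentric coordinate balls $B''\Subset B'\Subset B\Subset M$. Countably many such $B''$ cover $M$. By Lemma \ref{l:fibres}(1), it is then enough to prove the following: for almost every $\gamma$ and for \emph{every} $\lam\in B''$, no non-zero vector at $\gamma(\lam)$ has a bounded two-sided orbit.

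By Fubini's theorem, for almost every $\gamma$, the point $\gamma(\lam)$ is Oseledets regular for $\mu_\lam$ for almost every $\lam$. We first show that $E^u(\gamma(\lam))$ coincides almost everywhere with a meromorphic map $B'\to\mathrm{Gr}(p,k)$. Let $A_n(\lam)$ be the matrix $\bigwedge^pDf_\lam^n$ at the point $\cF^{-n}\gamma(\lam)$. The function $\log\|A_n\|$ is psh, and \eqref{e:norm} gives
\[
\int\log\|A_n\|\,d\cM=nL+O(1)
\]
near $\overline B$. As $L$ is pluriharmonic, the average mass of $dd^c\log\|A_n\|$ on $B$ is bounded. By Fatou's lemma, for almost every $\gamma$ this mass is bounded along a subsequence. Along it, the currents $dd^c\log\|A_n\|$ have potentials which are bounded in $L^1$ near $\overline{B'}$. These potentials have the form $\log\|e^{h_n}A_n\|$ with $h_n$ holomorphic. Hence a subsequence of $e^{h_n}A_n$ converges on $B'$ to a holomorphic matrix $A\not\equiv0$. The top exponent of $\bigwedge^pDf_\lam$ is simple. So, by Oseledets' theorem, the image of $A(\lam)$ is the line $\bigwedge^pE^u(\gamma(\lam))$ for almost every $\lam$. This proves the assertion, and the same holds for $E^s$.

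Take a proper modification of $B'$ on which both maps become holomorphic. Let $v$ be a local holomorphic section of $E^u$ on it. The psh functions $n^{-1}\log\|Df^{-n}v\|$ are locally uniformly bounded above. By Theorem \ref{t:dT}, their upper limit is at most $-\frac12\log2$ almost everywhere. By Hartogs' lemma, on every compact set they are at most $-c$ for large $n$, where $c:=\frac14\log2$. The same applies to $E^s$. So there is a finite measurable function $C(\gamma)$ such that
\begin{equation}\label{e:pesin}
\|Df_\lam^{-n}|_{E}\|\le C(\gamma)e^{-cn}\qquad\text{and}\qquad\|Df_\lam^{n}|_{F}\|\le C(\gamma)e^{-cn}
\end{equation}
for all $n\ge0$, all $\lam\in B''$, and all values $E,F$ at $\lam$ of the meromorphic maps $E^u,E^s$.

These maps are equivariant under $\cF$. By Poincar\'e recurrence, $C(\cF^n\gamma)$ is bounded along a sequence $n\to+\infty$ and along a sequence $n\to-\infty$. Apply \eqref{e:pesin} to these $\cF^n\gamma$. We see that non-zero vectors of $E$ have unbounded forward orbits, and non-zero vectors of $F$ have unbounded backward orbits. Together with \eqref{e:pesin}, this shows that $E\oplus F=\C^k$, and that no non-zero vector has a bounded two-sided orbit.
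\end{proof}

\begin{proof}[Proof of Theorem \ref{t:equiv}]
Two distinct elements of $\mathcal P_n$ never meet, since a saddle is a simple fixed point of $f_\lam^n$.

Assume {\bf(S1)}. By Proposition \ref{p:saddles} and Theorem \ref{t:DS}, we have $D^{-n}\Card\mathcal P_n\to1$, so {\bf(S3)} holds. The same results show that, for each $\lam$, the set $e_\lam(\mathcal P_n)$ differs from the set of $n$-periodic $J$-saddles by $o(D^n)$ points. Hence the functions
\[
\lam\mapsto D^{-n}\sum_{\gamma\in\mathcal P_n}L(\gamma(\lam))
\]
converge pointwise to $L$. They are locally uniformly bounded. They are also pluriharmonic, as the product of the unstable multipliers of $\gamma(\lam)$ is holomorphic and does not vanish. This gives {\bf(S2)}.

Assume {\bf(S3)}. Some subsequence of $D^{-n}\sum_{\gamma\in\mathcal P_n}\delta_\gamma$ converges to a non-zero invariant measure. By Theorem \ref{t:DS}, Lemma \ref{l:web} applies to it. We obtain an equilibrium web and {\bf(S4)}.

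In view of Corollary \ref{c:persist}, the conditions {\bf(S1)}--{\bf(S4)} are equivalent, and they provide an equilibrium web. By Proposition \ref{p:lamination}, the graphs of $\cJ$ which meet no other graph of $\cJ$ then form an equilibrium lamination. Finally, {\bf(S5)} implies that the compact set $e_\lam(\cJ)$ has full $\mu_\lam$-measure, which gives {\bf(S4)}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:measures}]
By Theorem \ref{t:dT}, the measure $\nu$ has no zero exponent. By {\bf(S4)} and Lemma \ref{l:fibres}(1), the fibre $e_{\lam_0}^{-1}(z)$ is a single point for $\nu$-almost every $z$. So $\nu$ has a unique lift $\cM$ to $\cJ$. This lift is invariant and isomorphic to $\nu$.

Fix $\lam\in M$. By Lemma \ref{l:fibres}(2), the fibres of $e_\lam$ have zero topological entropy. The entropy lost under a continuous factor map is at most the supremum of the topological entropies of the fibres \cite{LW77}. Therefore the ergodic measure $\nu_\lam$ has the same entropy as $\cM$, which is larger than $h_*$. As in \cite{BR22}, the entropy now controls the exponents at every parameter: by Theorem \ref{t:dT}, the measure $\nu_\lam$ has $p$ positive and $q$ negative exponents. By Lemma \ref{l:fibres}(1) again, $e_\lam$ is injective on a set of full $\cM$-measure.
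\end{proof}

\appendix

\section{Counting the $J$-saddles}\label{a:saddles}

We prove Proposition \ref{p:saddles}. On a $p$-dimensional complex manifold immersed in $\C^k$, let $m$ be the Monge--Amp\`ere measure $(dd^cG^+)^p$ of the restriction of $G^+$. It satisfies $m(f(A))=D\,m(A)$. Since $G^+$ is continuous, $m$ gives no mass to proper analytic subsets, and it varies continuously with the manifold.

\begin{lemma}\label{l:conditional}
For $\mu$-almost every $z$, the support of $m$ on $W^u(z)$ contains $z$ and is contained in $J$. The conditional measures of $\mu$ along unstable manifolds are proportional to $m$.
\end{lemma}

\begin{proof}
Suppose that $m$ vanishes on a small ball $Y\subset W^u(z)$ centred at $z$, and let $\chi$ be a cut-off function on $Y$. On $Y$, the form $d_+^{-n}(f^n)^*\omega_{FS}$ has a potential $G^++O(d_+^{-n})$. For $n_1\le\dots\le n_p<n$, integration by parts and the Chern--Levine--Nirenberg inequality give
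\[
\int_Y\chi\bigwedge_{i=1}^p(f^{n_i})^*\omega_{FS}\le Cd_+^{n_1+\dots+n_p}\,d_+^{-n_1}\le Cd_+^{(p-1)n}.
\]
So the graph of $(f,\dots,f^{n-1})$ over a smaller ball has volume at most $Cn^pd_+^{(p-1)n}$. By Lelong's inequality, as in \cite{G03}, the topological entropy of $f$ on a neighbourhood of $z$ in $Y$ is at most $(p-1)\log d_+<\log D$. But the local entropy of $\mu$ along unstable manifolds equals $\log D$ almost everywhere \cite[Part II]{LY85}. Hence $z\in\Supp m$ for almost every $z$.

Take a measurable partition $\xi$ as in \cite[Part I]{LY85}. Its atom $\xi(z)$ is a relatively compact neighbourhood of $z$ in $W^u(z)$, the partitions $f^{-n}\xi$ increase to the partition into points, and $H_\mu(f^{-n}\xi\,|\,\xi)=n\log D$. The function $a(z):=m(\xi(z))$ is positive and finite, and
\[
\pi_n(z):=\frac{m\big((f^{-n}\xi)(z)\big)}{m(\xi(z))}=D^{-n}\,\frac{a(f^nz)}{a(z)}\le1 .
\]
A coboundary which is bounded above has integral zero. So $-\int\log\pi_n\,d\mu=H_\mu(f^{-n}\xi\,|\,\xi)$. By the equality case in Jensen's inequality, $\pi_n(z)$ is the conditional $\mu$-measure of $(f^{-n}\xi)(z)$ in $\xi(z)$. As this holds for all $n$, the conditional measure on $\xi(z)$ is $m/a(z)$. The sets $f^n(\xi(f^{-n}z))$ exhaust $W^u(z)$, so the support of $m$ on $W^u(z)$ lies in $J$.
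\end{proof}

We use the following standard consequences of the theory of Lyapunov charts and of Katok's closing lemma, see \cite{K80} and \cite[Chapter 15]{BP07}. There are compact sets $\Lambda$, of measure arbitrarily close to $1$, on which $W^u_\loc(z)$ and $W^s_\loc(z)$ have uniform size and depend continuously on $z$. For close $z,z'\in\Lambda$, the intersection $W^s_\loc(z)\cap W^u_\loc(z')$ is a single point $[z,z']$. Moreover, there are $C,c,r_0>0$ such that, whenever $z,f^nz\in\Lambda$ and $n$ is large:
\begin{itemize}
\item[(P1)] if $z'\in W^u_\loc(z)$ and $\|f^jz'-f^jz\|\le r_0e^{-c\min(j,n-j)}$ for $0\le j\le n$, then $f^nz'\in W^u_\loc(f^nz)$;
\item[(P2)] if $\|f^nz-z\|\le r\le r_0$, there is an $n$-periodic saddle $w$ with $\|w-[z,f^nz]\|\le Ce^{-cn}$ and
\begin{equation}\label{e:shadow}
\|f^jw-f^jz\|\le Cre^{-c\min(j,n-j)}\qquad\text{for }0\le j\le n .
\end{equation}
The local stable and unstable manifolds of $w$ have uniform size, and they are uniformly $C^1$-close to those of $z$ when $r$ is small.
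\end{itemize}

\begin{proof}[Proof of Proposition \ref{p:saddles}]
Fix $\eps>0$. Take $\Lambda$ with $\mu(\Lambda)>1-\eps$, such that Lemma \ref{l:conditional} and its version for $f^{-1}$ hold at every point of $\Lambda$. Let $r>0$ be small.

We first check that the points $w$ given by (P2) are $J$-saddles. By the continuity of $m$ and the compactness of $\Lambda$, the measure $m$ does not vanish on $W^u(w)$. Moreover $W^s(w)$ meets $W^u(z)$ transversally. By the inclination lemma, compact parts of $W^u(w)$ are limits of parts of the iterates of $W^u(z)$. On these, $m$ is carried by $J$, so the same is true on $W^u(w)$. Hence $J\cap W^u(w)$ is not contained in a proper analytic subset. The argument for $W^s(w)$ is symmetric.

Choose finitely many disjoint compact subsets of $\Lambda$, called \emph{cells}, of diameter at most $r$ and of total measure larger than $1-2\eps$. Let $\tau>0$ be the least distance between two cells. On each cell, $z'\in W^u_\loc(z)$ is a closed equivalence relation, whose classes we call \emph{plaques}. After discarding a set of measure at most $\eps$, we subdivide the cells into finitely many disjoint compact unions of plaques $Q$, of positive measure, such that:
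\begin{enumerate}
\item the $m$-measures of the plaques of $Q$ are positive, with ratios at most $1+\eps$;
\item $\|[z,z']-z\|<\tau/3$ for all $z,z'\in Q$.
\end{enumerate}
The second property holds as soon as the local unstable manifolds through $Q$ are close enough to each other. The compact sets $[Q,Q]$ are pairwise disjoint. For different cells this follows from (2). Within one cell, they lie on different local unstable manifolds. Hence, for large $n$, the saddles that (P2) associates to points of $Q\cap f^{-n}Q$ are different for different $Q$.

Fix such a saddle $w$, and let $Z$ be the set of $z\in Q\cap f^{-n}Q$ satisfying \eqref{e:shadow}. By (P1), for every plaque $P$ of $Q$, the set $f^n(Z\cap P)$ is contained in a single plaque of $Q$. So $m(Z\cap P)\le(1+\eps)D^{-n}m(P)$. By Lemma \ref{l:conditional},
\[
\mu(Z)\le(1+\eps)D^{-n}\mu(Q).
\]
As $w$ varies, these sets $Z$ cover $Q\cap f^{-n}Q$, whose measure tends to $\mu(Q)^2$ by mixing. For large $n$, the set $Q$ therefore produces at least $(1-\eps)\mu(Q)D^n$ points $w\in P_n$. When $r$ is small, each of the pairs $(w,E^u(w))$ is uniformly close to $(z,E^u(z))$ for all $z\in Q$.

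By Theorem \ref{t:DS}, we have $\Card P_n\le(1+o(1))D^n$. Letting $n\to\infty$, then $r\to0$, then $\eps\to0$, we obtain
\[
D^{-n}\sum_{w\in P_n}\delta_{(w,E^u(w))}\to\hat\mu .
\]
This gives the first assertion. Since $P_n$ is invariant, we have $\sum_{w\in P_n}L(w)=\sum_{w\in P_n}\log\jac(D_wf|E^u(w))$. The second assertion then follows from \eqref{e:L}.
\end{proof}

\begin{thebibliography}{dTDK26}

\bibitem[BP07]{BP07} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem[BLS93a]{BLS93a} E. Bedford, M. Lyubich, and J. Smillie, Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents, \emph{Invent. Math.} 112 (1993).

\bibitem[BLS93b]{BLS93b} E. Bedford, M. Lyubich, and J. Smillie, Distribution of periodic points of polynomial diffeomorphisms of $\C^2$, \emph{Invent. Math.} 114 (1993).

\bibitem[BS98]{BS98} E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\C^2$. V: Critical points and Lyapunov exponents, \emph{J. Geom. Anal.} 8 (1998).

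\bibitem[BD17]{BD17} P. Berger and R. Dujardin, On stability and hyperbolicity for polynomial automorphisms of $\C^2$, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017).

\bibitem[BBD18]{BBD18} F. Berteloot, F. Bianchi, and C. Dupont, Dynamical stability and Lyapunov exponents for holomorphic endomorphisms of $\P^k$, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem[BBr22]{BBr22} F. Berteloot and M. Br\'evard, Ramification current, post-critical normality and stability of holomorphic endomorphisms of $\P^k$, arXiv:2211.13636.

\bibitem[BBu25]{BBu25} F. Berteloot and X. Buff, On the stability of holomorphic families of endomorphisms of $\P^k$, arXiv:2501.07675.

\bibitem[B19]{B19} F. Bianchi, Misiurewicz parameters and dynamical stability of polynomial-like maps of large topological degree, \emph{Math. Ann.} 373 (2019).

\bibitem[BJX26]{BJX26} F. Bianchi, Z. Ji, and J. Xie, Equilibrium webs and stability for arbitrary families of endomorphisms of projective spaces, arXiv:2611.06211.

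\bibitem[BR22]{BR22} F. Bianchi and K. Rakhimov, Strong probabilistic stability in holomorphic families of endomorphisms of $\P^k(\C)$ and polynomial-like maps, arXiv:2206.04165.

\bibitem[BrD01]{BrD01} J.-Y. Briend and J. Duval, Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $\P^k(\C)$, \emph{Publ. Math. IH\'ES} 93 (2001).

\bibitem[CD26]{CD26} S. Cantat and R. Dujardin, Multiplier rigidity for complex H\'enon maps, arXiv:2603.09445.

\bibitem[dM03]{dM03} L. DeMarco, Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity, \emph{Math. Ann.} 326 (2003).

\bibitem[dT04]{dT04} H. de Th\'elin, Sur la laminarit\'e de certains courants, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 37 (2004).

\bibitem[dT08]{dT08} H. de Th\'elin, Sur les exposants de Lyapounov des applications m\'eromorphes, \emph{Invent. Math.} 172 (2008).

\bibitem[dT10]{dT10} H. de Th\'elin, Sur les automorphismes r\'eguliers de $\C^k$, \emph{Publ. Mat.} 54 (2010).

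\bibitem[dTDK26]{dTDK26} H. de Th\'elin, T.-C. Dinh, and L. Kaufmann, Quantitative dynamics of complex H\'enon maps, arXiv:2609.36105.

\bibitem[DS05]{DS05} T.-C. Dinh and N. Sibony, Dynamics of regular birational maps in $\P^k$, \emph{J. Funct. Anal.} 222 (2005).

\bibitem[DS16]{DS16} T.-C. Dinh and N. Sibony, Equidistribution of saddle periodic points for H\'enon-type automorphisms of $\C^k$, \emph{Math. Ann.} 366 (2016).

\bibitem[Du07]{Du07} R. Dujardin, Continuity of Lyapunov exponents for polynomial automorphisms of $\C^2$, \emph{Ergodic Theory Dynam. Systems} 27 (2007).

\bibitem[Du22]{Du22} R. Dujardin, Geometric methods in holomorphic dynamics, \emph{Proc. ICM 2022}, arXiv:2109.04185.

\bibitem[DL15]{DL15} R. Dujardin and M. Lyubich, Stability and bifurcations for dissipative polynomial automorphisms of $\C^2$, \emph{Invent. Math.} 200 (2015).

\bibitem[G03]{G03} M. Gromov, On the entropy of holomorphic maps, \emph{Enseign. Math.} 49 (2003).

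\bibitem[K80]{K80} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).

\bibitem[LW77]{LW77} F. Ledrappier and P. Walters, A relativised variational principle for continuous transformations, \emph{J. London Math. Soc.} 16 (1977).

\bibitem[LY85]{LY85} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms, Parts I and II, \emph{Ann. of Math.} 122 (1985).

\bibitem[Ly83]{Ly83} M. Lyubich, Some typical properties of the dynamics of rational mappings, \emph{Russian Math. Surveys} 38 (1983).

\bibitem[MSS83]{MSS83} R. Ma\~n\'e, P. Sad, and D. Sullivan, On the dynamics of rational maps, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 16 (1983).

\bibitem[Si99]{Si99} N. Sibony, Dynamique des applications rationnelles de $\P^k$, \emph{Panor. Synth\`eses} 8, Soc. Math. France, 1999.

\end{thebibliography}

\end{document}
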